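\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[T1]{fontenc}
\usepackage[centering]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\sub}{\operatorname{Sub}}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\alt}{\operatorname{Alt}}
\newcommand{\st}{\operatorname{St}}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{question}[defin]{Question}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{lem}[defin]{Lemma}

\begin{document}

\title[Confined subgroups of the Neretin groups]{Confined subgroups, minimal actions and approximate lattices of the Neretin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
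We classify the confined subgroups and the Uniformly Recurrent Subgroups of the Neretin groups, and we prove that these groups contain no approximate lattice.
\end{abstract}

\maketitle

\section{Introduction}

The closed subgroups of a second countable locally compact group $G$ form a compact space $\sub(G)$ for the Chabauty topology, on which $G$ acts by conjugation. The minimal subsets of this action are the \emph{Uniformly Recurrent Subgroups} (URS's) of Glasner and Weiss \cite{GW}. They record the stabilizers of the minimal actions of $G$ on compact spaces. A closed subgroup is \emph{confined} if the trivial subgroup is not a limit of its conjugates. Every member of a URS other than $\{\{1\}\}$ is confined, and so is every cocompact subgroup when $G$ is not compact.

This article is about the Neretin groups $\N_{d,k}$, $d,k\geq 2$, of almost automorphisms of rooted trees \cite{Ner}. They are non-discrete, compactly generated and simple \cite{Kap,CDM}. Bader, Caprace, Gelander and Mozes proved that they have no lattices \cite{BCGM}. Zheng then determined their invariant random subgroups: there are only the obvious ones \cite{Zhe}. The topological counterpart of her theorem cannot take the same form, since the stabilizers of the ends of the tree form a URS. We consider the following two problems.

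\begin{question}\label{q-conf}
What are the confined subgroups and the URS's of $\N_{d,k}$?
\end{question}

\begin{question}\label{q-app}
Does $\N_{d,k}$ contain an approximate lattice?
\end{question}

For discrete groups of homeomorphisms, confined subgroups are well understood. The commutator lemma of Le Boudec and Matte Bon says that a confined subgroup contains the derived subgroup of the rigid stabilizer of some non-empty open set \cite{LM-comm}. The URS's of Thompson's groups were found in \cite{LM-sub}, and the confined subgroups of alternating topological full groups in \cite{MB}. The commutator lemma is false for non-discrete groups, as shown by the cocompact lattices in the automorphism group of a regular tree. Nor can one simply apply it to a dense countable subgroup, which a closed subgroup may intersect trivially.

Question \ref{q-conf} was taken up by Caprace, Le Boudec and Matte Bon \cite{CLM}, who settled two cases. They proved that no relatively amenable subgroup of $\N_{d,k}$ is confined, and that a proper closed cocompact subgroup has finite index in the stabilizer of an end. To our knowledge the general case has remained open, and so has Question \ref{q-app}. We answer both questions.

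\subsection*{Confined subgroups and minimal actions}

Write $\N=\N_{d,k}$, and let $X$ be the boundary of the tree. For a finite set $F\subset X$, let $\st(F)$ be its setwise stabilizer in $\N$, and $\st^0(F)$ the group of elements that act trivially on a neighbourhood of $F$. Both are equal to $\N$ when $F$ is empty.

\begin{thm}\label{thm-conf}
A closed subgroup $H\leq \N$ is confined if and only if there is a finite set $F\subset X$ such that
\[\st^0(F)\leq H\leq \st(F).\]
\end{thm}

The quotient of $\st(F)$ by the closure of $\st^0(F)$ is the discrete group $\Z\wr\sym(F)$ (Lemma \ref{lem-germs}). So the confined subgroups are parametrized by the pairs formed by a finite set $F$ and a subgroup of $\Z\wr\sym(F)$.

An element fixing $x\in X$ shifts the ray towards $x$ by some integer. For $m\geq 0$, let $\N_{x,m}$ be the group of elements that fix $x$ and whose shift at $x$ lies in $m\Z$.

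\begin{cor}\label{cor-urs}
The URS's of $\N$ are $\{\{1\}\}$, $\{\N\}$, and the pairwise distinct sets $\mathcal X_m=\{\N_{x,m} : x\in X\}$, $m\geq 0$.
\end{cor}

A minimal action is \emph{topologically free} if the points with trivial stabilizer are dense.

\begin{cor}\label{cor-flow}
Let $\N$ act continuously and minimally on a compact space $Y$ with more than one point. Then the action is topologically free, or there is a continuous equivariant map $Y\to X$.
\end{cor}

\subsection*{Approximate lattices}

A symmetric subset $\Lambda\subset G$ containing $1$ is an \emph{approximate subgroup} if $\Lambda^2\subset E\Lambda$ for some finite set $E$. It is an \emph{approximate lattice} if moreover it meets every compact set in a finite set, and $G=\Lambda D$ for some Borel set $D$ of finite Haar measure. This is the definition of Hrushovski \cite{Hru}. It covers lattices, as well as the uniform approximate lattices introduced by Bj\"orklund and Hartnick \cite{BH}. A group without lattices may well contain approximate lattices: an example is $\mathbb Q_p$, with the set of elements of $\Z[1/p]$ of real absolute value at most $1$. The following therefore strengthens the theorem of \cite{BCGM}.

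\begin{thm}\label{thm-app}
The group $\N$ contains no approximate lattice.
\end{thm}

\subsection*{About the proofs}

We rely on the method that Le Boudec and Matte Bon devised in \cite{LM-free} to construct groups without URS's. One intersects a subgroup with a large open subgroup $G_n$, saturates it by a small compact subgroup $U_n$, studies the result in the quotient $G_n/U_n$, and passes to the limit in the Chabauty space. In \cite{LM-free} the quotients are infinite groups whose URS's are already known. Here they are finite symmetric groups, which already play a central role in \cite{BCGM,Zhe}, and the qualitative input must be replaced by counting.

The difficulty is that confinement carries no obvious volume information, unlike finite covolume. The main new point is that it nevertheless forces a subgroup of at most exponential index in a large symmetric group (Lemma \ref{lem-count} and Proposition \ref{prop-limit}). The identity that starts the count is the one behind the discrete commutator lemma. This gives information on a limit of conjugates of $H$. A second use of truncation and saturation brings it back to $H$ itself (Proposition \ref{prop-open}).

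Besides simplicity and basic properties of the Chabauty topology, we use two results without proof. Theorem \ref{thm-conf} uses the fact that $\N$ is isolated in $\sub(\N)$ \cite{CLM}. Theorem \ref{thm-app} uses the Breuillard--Green--Tao theorem \cite{BGT}.

\subsection*{Organization}

Section \ref{s-prelim} fixes notation. Section \ref{s-approx} sets up the approximation and contains the counting arguments. Theorem \ref{thm-conf} and its corollaries are proved in Section \ref{s-conf}, and Theorem \ref{thm-app} in Section \ref{s-app}.

\section{Preliminaries}\label{s-prelim}

The space $\sub(G)$ is compact and metrizable. The subgroups meeting a given open set form an open subset, and those meeting a given compact set form a closed subset. If $H_n\to H$ and $h_n\in H_n$ converges to $h$, then $h\in H$. Intersection with an open subgroup, and projection modulo a compact normal subgroup, are continuous maps between Chabauty spaces (see \cite[\S 2]{LM-free}).

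If a closed set $\HH\subset\sub(G)$ does not contain $\{1\}$, then by compactness some compact set $C\subset G\setminus\{1\}$ meets every member of $\HH$. In particular $H$ is confined if and only if some compact set $C\subset G\setminus\{1\}$ meets every conjugate of $H$.

Let $T_{d,k}$ be the rooted tree in which the root has $k$ children and all other vertices have $d$ children, and let $X=\partial T_{d,k}$. A \emph{ball} is the set of ends below a vertex other than the root, and its \emph{level} is the level of that vertex. A \emph{homothety} between two balls is a map induced by an isomorphism of the corresponding rooted subtrees. An \emph{isometry} of a ball is a homothety onto itself. By a \emph{partition} we mean a partition of $X$ into balls. The group $\N$ consists of the homeomorphisms of $X$ that restrict to a homothety on each ball of some partition.

For a partition $\PP$, let $U(\PP)$ be the group of elements that act as an isometry on each ball of $\PP$. These groups are compact and open, and form a basis of identity neighbourhoods in $\N$. For a clopen set $\alpha\subset X$, the \emph{rigid stabilizer} $R(\alpha)$ is the group of elements acting trivially outside $\alpha$. The setwise stabilizer of $\alpha$ is the open subgroup $R(\alpha)\times R(X\setminus\alpha)$. If $\alpha\neq\varnothing$, then $R(\alpha)$ acting on $\alpha$ is a copy of a Neretin group $\N_{d,k'}$, $k'\geq2$, acting on its boundary. The following facts therefore apply to $R(\alpha)$ too.

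\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} The group $\N$ is non-discrete and abstractly simple \cite{Kap}, \cite[\S 6.3]{CDM}.
\item\label{N2} The group $\N$ is an isolated point of $\sub(\N)$ \cite[Cor.\ 4.10]{CLM}.
\item\label{N3} Given two lists of $r$ disjoint balls, neither of which covers $X$, any homotheties between corresponding balls extend to an element of $\N$.
\end{enumerate}
Fact \ref{N3} holds because every partition has cardinality congruent to $k$ modulo $d-1$, so that the two complements can be cut into the same number of balls. It implies that $\N$ maps any proper clopen set into any non-empty open set, and that $\N$ is transitive on $r$-tuples of distinct points for every $r$.

\begin{lem}\label{lem-gen}
If $\alpha,\beta$ are clopen and $\alpha\cap\beta\neq\varnothing$, then $R(\alpha)$ and $R(\beta)$ generate $R(\alpha\cup\beta)$.
\end{lem}

\begin{proof}
Let $M$ be the group they generate, and let $\sigma$ be a proper clopen subset of $\alpha\cup\beta$. By symmetry we may assume that $\sigma$ does not contain $\beta$. Some $g\in R(\beta)$ maps $\sigma\cap\beta$ into $\alpha\cap\beta$. Then $g\sigma\subset\alpha$, so $R(\sigma)\leq M$. The groups $R(\sigma)$ generate a non-trivial normal subgroup of $R(\alpha\cup\beta)$, and we conclude by \ref{N1}.
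\end{proof}

For $g\in\N$ and $x\in X$, the \emph{shift} $\kappa(g,x)$ is the level of $g\beta$ minus the level of $\beta$, for any small enough ball $\beta$ containing $x$. The function $\kappa$ is locally constant, and $\kappa(gh,x)=\kappa(g,hx)+\kappa(h,x)$. For a finite set $F$, the formula $g(x,n)=(gx,n+\kappa(g,x))$ defines an action of $\st(F)$ on $F\times\Z$, and thus a continuous homomorphism $\theta_F\colon\st(F)\to\Z\wr\sym(F)$.

\begin{lem}\label{lem-germs}
The map $\theta_F$ is onto, and its kernel is the closure of $\st^0(F)$.
\end{lem}

\begin{proof}
Surjectivity follows from \ref{N3}. The kernel is closed and contains $\st^0(F)$. If $g$ is in the kernel and $n$ is large, then $g$ acts as an isometry on each ball of level $n$ that meets $F$. Replacing $g$ by the identity on these balls gives an element of $\st^0(F)$, which tends to $g$ as $n\to\infty$.
\end{proof}

\section{Approximation by finite symmetric groups}\label{s-approx}

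\subsection{Truncation and saturation}\label{ss-trunc}

Fix a partition $\PP$. For $n\geq0$, let $\PP_n$ be the partition obtained by cutting each ball of $\PP$ into its $d^n$ sub-balls of depth $n$. Let $G_n$ be the group of elements that map each ball of $\PP_n$ homothetically onto a ball of $\PP_n$, and let $U_n=U(\PP_n)$. The compact open subgroups $G_n$ increase, the subgroups $U_n$ decrease to $\{1\}$, and $U_n$ is normal in $G_n$. So $(G_n,U_n)$ is a bi-approximation of the open subgroup $\bigcup G_n$, in the sense of \cite[\S 3]{LM-free}. We have
\begin{equation}\label{e-index}
G_n/U_n=\sym(\PP_n),\qquad [U_0:U_n]\leq (d!)^{|\PP_n|},
\end{equation}
since $[U_j:U_{j+1}]=(d!)^{|\PP_j|}$ and $\sum_{j<n}|\PP_j|\leq|\PP_n|$.

\begin{defin}
For $H\leq\N$, we denote by $A(H,\PP_n)$ the image of $H\cap G_n$ in $\sym(\PP_n)$.
\end{defin}

The preimage $(H\cap G_n)U_n$ of this group is the trunc-saturation of $H$ considered in \cite{LM-free}. The important feature of \eqref{e-index} is that $[U_0:U_n]$ is only exponential in $|\PP_n|$, whereas the order of $G_n/U_n$ is factorial.

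\subsection{Large subgroups of symmetric groups}

The first lemma is a rough version of a statement used in \cite{BCGM}. We give a short proof based on Bochert's argument \cite{Boc}.

\begin{lem}\label{lem-alt}
Let $B\geq1$, $\varepsilon=(3B)^{-2}$ and $m\geq1/\varepsilon$. Every subgroup $A\leq\sym(m)$ of index at most $B^m$ contains $\alt(Z)$ for some set $Z$ with $|Z|\geq\varepsilon m$.
\end{lem}

\begin{proof}
We first recall why a group $A_0$ of permutations of $r$ points with no $3$-cycle has order at most $r^{r/2}$. Let $S$ be a set of minimal size whose pointwise stabilizer is trivial. It suffices to show that $|S|\leq r/2$. Otherwise the complement of $S$ is smaller than $S$, so some $g\neq1$ is supported in $S$. Let $x$ be moved by $g$. By minimality some $h\neq1$ fixes $S\setminus\{x\}$ pointwise, and $h$ must move $x$. The supports of $g$ and $h$ meet exactly in $x$, so $[g,h]$ is a $3$-cycle, a contradiction.

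Now join two points if some $3$-cycle of $A$ moves both, and let $Z_1,\dots,Z_s$ be the connected components that are not singletons. The $3$-cycles of $A$ generate $\prod\alt(Z_i)$, and $A$ permutes the sets $Z_i$. Suppose that $z_i=|Z_i|<\varepsilon m$ for all $i$. Once the image of one point of $Z_i$ is chosen, each other point has at most $z_i$ possible images. So the number of restrictions to $Z_i$ of elements of $A$ is at most
\[m\,z_i^{z_i-1}\leq\varepsilon^{z_i-1}m^{z_i}\leq(\sqrt\varepsilon\, m)^{z_i}.\]
The pointwise stabilizer of $\bigcup Z_i$ acts on the remaining $r$ points without $3$-cycles, so its order is at most $m^{r/2}\leq(\sqrt\varepsilon\,m)^r$. Hence $|A|\leq(m/3B)^m$. Since $m!\geq(m/e)^m$, this contradicts $|A|\geq m!/B^m$.
\end{proof}

The second lemma says that a large part of the ``antidiagonal'' of $\sym(q)\times\sym(q)$ cannot lie in a coset of a subgroup that is close in size to the diagonal.

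\begin{lem}\label{lem-count}
Let $Y\subset\sym(q)$, and let $A\leq\sym(q)\times\sym(q)$ contain $(\tau\sigma^{-1},\tau^{-1}\sigma)$ for all $\sigma,\tau\in Y$. Then
\[|A|\geq\frac{|Y|^3}{2^q\,q!}.\]
\end{lem}

\begin{proof}
Let $z(a)$ be the order of the centralizer of $a\in\sym(q)$. If $(a,b)=(\tau\sigma^{-1},\tau^{-1}\sigma)$, then $\tau=a\sigma$ and $b=\sigma^{-1}a^{-1}\sigma$. So at most $z(a)$ pairs $(\sigma,\tau)$ give the same $(a,b)$, and
\[|A|\geq\sum_{\sigma\in Y}\sum_{\tau\in Y}\frac1{z(\tau\sigma^{-1})}.\]
The sum of $z(a)$ over $\sym(q)$ is $q!$ times the number of conjugacy classes, hence is at most $2^qq!$. By the Cauchy--Schwarz inequality, each inner sum is at least $|Y|^2/(2^qq!)$.
\end{proof}

\subsection{Subgroups whose conjugates meet a compact set}\label{ss-pigeon}

In this paragraph we fix a non-empty compact set $C\subset\N\setminus\{1\}$. Say that $c\in\N$ \emph{displaces} a ball $\alpha$ if it maps $\alpha$ homothetically onto a ball disjoint from $\alpha$.

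\begin{lem}\label{lem-disp}
There exist pairwise disjoint balls $\alpha_1,\dots,\alpha_r$ that do not cover $X$, and for $t=1,\dots,M$ an element $c_t\in\N$, an index $i(t)$ and a partition $\PP^t$, such that:
\begin{enumerate}[label=(\roman*)]
\item $c_t$ displaces $\alpha_{i(t)}$, and both $\alpha_{i(t)}$ and $\beta_t=c_t\alpha_{i(t)}$ belong to $\PP^t$;
\item $C\subset\bigcup_t U(\PP^t)c_t$.
\end{enumerate}
\end{lem}

\begin{proof}
Every non-trivial element displaces some ball, and displacing a given ball is an open condition. So there are balls $\alpha_1,\dots,\alpha_r$ such that each $c\in C$ displaces one of them. This property is kept when the $\alpha_i$ are replaced by sub-balls, so we may take them disjoint and not covering $X$. For $c\in C$, choose $\alpha_i$ displaced by $c$ and a partition $\PP$ containing $\alpha_i$ and $c\alpha_i$. The open sets $U(\PP)c$ cover $C$, and we extract a finite subcover.
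\end{proof}

We keep this notation, and put $M_n=\sum_t[U(\PP^t):U(\PP^t_n)]$. Then $M_0=M$, and by \eqref{e-index} there is $B\geq1$ such that
\begin{equation}\label{e-Mn}
M_n\leq B^{d^n}\quad\text{for all }n\geq0.
\end{equation}
Every element of $U(\PP^t)c_t$ maps $\alpha_{i(t)}$ homothetically onto $\beta_t$.

The next lemma is adapted from the proof of the commutator lemma \cite{LM-sub,LM-comm}. The factors $u,u'$ are the price of working in a non-discrete group.

\begin{lem}\label{lem-pigeon}
Let $H\leq\N$ be a subgroup all of whose conjugates meet $C$. Let $n\geq0$, and let $E_i\subset R(\alpha_i)$ be non-empty finite sets, $i=1,\dots,r$. Then there exist an index $t$, elements $c\in U(\PP^t)c_t$ and $g\in R(X\setminus\alpha_{i(t)})$, and a subset $Y\subset E_{i(t)}$ with $|Y|\geq|E_{i(t)}|/M_n$, with the following property. For all $\sigma,\tau\in Y$, the group $g^{-1}Hg$ contains an element
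\begin{equation}\label{e-key}
\tau\,u'\,(c\,\tau^{-1}\sigma\,c^{-1})\,u^{-1}\sigma^{-1},\qquad u,u'\in U(\PP^t_n).
\end{equation}
\end{lem}

\begin{proof}
The set $C$ is covered by $M_n$ cosets $U(\PP^t_n)c$ with $c\in U(\PP^t)c_t$. For each $(\sigma_1,\dots,\sigma_r)\in\prod E_i$, the group $\gamma^{-1}H\gamma$ with $\gamma=\sigma_1\cdots\sigma_r$ meets one of these cosets. So one coset $U(\PP^t_n)c$ is met for a proportion at least $1/M_n$ of the tuples. By averaging, we can fix the coordinates of index different from $i(t)$ so that the set $Y$ of suitable values of the remaining coordinate has proportion at least $1/M_n$.

Let $g$ be the product of the fixed coordinates. The groups $R(\alpha_i)$ commute, so $\gamma=g\sigma$ where $\sigma$ is the remaining coordinate. Thus for $\sigma\in Y$ the group $g^{-1}Hg$ contains $h_\sigma=\sigma u_\sigma c\sigma^{-1}$ for some $u_\sigma\in U(\PP^t_n)$. The product $h_\tau h_\sigma^{-1}$ has the form \eqref{e-key}.
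\end{proof}

Note that the middle factor of \eqref{e-key} is supported in $\beta_t$, whereas $\sigma$ and $\tau$ are supported in $\alpha_{i(t)}$.

\section{Confined subgroups}\label{s-conf}

\subsection{Rigid stabilizers in limits of conjugates}

In this paragraph $\HH\subset\sub(\N)$ is a non-empty closed invariant set that does not contain $\{1\}$. We choose a compact set $C\subset\N\setminus\{1\}$ meeting every member of $\HH$, and use the notation of \S\ref{ss-pigeon}.

\begin{prop}\label{prop-limit}
There exist $H\in\HH$ and a ball $\alpha_0$ such that $H\cap R(\alpha_0)$ is open in $R(\alpha_0)$.
\end{prop}

\begin{proof}
Fix a member of $\HH$. Let $n\geq1$ and $q=d^n$. For each permutation of the $q$ sub-balls of depth $n$ of $\alpha_i$, choose an element of $R(\alpha_i)$ that realizes it by homotheties. Let $E_i$ be the set of these $q!$ elements. Lemma \ref{lem-pigeon} provides $t$, $c$, a conjugate $H_n\in\HH$ and a set $Y$, which we view as a subset of $\sym(q)$. By \eqref{e-Mn} we have $|Y|\geq q!/B^q$.

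Every factor of \eqref{e-key} permutes the balls of $\PP^t_n$ by homotheties, and $u,u'$ induce the trivial permutation. Use $c$ to identify the $q$ balls inside $\beta_t$ with the $q$ balls inside $\alpha_{i(t)}$. The element \eqref{e-key} then induces $\tau\sigma^{-1}$ inside $\alpha_{i(t)}$, induces $\tau^{-1}\sigma$ inside $\beta_t$, and fixes the other balls. By Lemma \ref{lem-count}, the group $A(H_n,\PP^t_n)$ has a subgroup supported on these $2q$ balls, of order at least
\[\frac{(q!)^2}{(2B^3)^q}\geq\frac{(2q)!}{(8B^3)^q}.\]
By Lemma \ref{lem-alt} there is $\varepsilon>0$, independent of $n$, such that for $n$ large
\[\alt(Z_n)\leq A(H_n,\PP^t_n)\quad\text{for some }Z_n\subset\PP^t_n\text{ with }|Z_n|\geq\varepsilon d^n.\]

We now restrict to an infinite set of integers $n$ for which $t$ is the same, and use the notation $(G_n,U_n)$ of \S\ref{ss-trunc} for $\PP=\PP^t$. Choose $j$ with $d^{-j}\leq\varepsilon$, and a ball $\alpha_0\in\PP_j$. For $n>j$ the ball $\alpha_0$ contains $d^{n-j}\leq|Z_n|$ balls of $\PP_n$. After conjugating $H_n$ by an element of $G_n$, we may assume that all of them belong to $Z_n$. Passing to a subsequence, we may also assume that $H_n$ converges to some $H\in\HH$.

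Let $v\in R(\alpha_0)$ be an isometry of $\alpha_0$. Choose $s_n\in R(\alpha_0)\cap U_{n-1}$ inducing a transposition of $\PP_n$. One of $v$ and $vs_n$ induces an element of $\alt(Z_n)$, so $H_n$ meets $vU_{n-1}$. As $U_{n-1}$ shrinks to $\{1\}$, we get $v\in H$. The isometries of $\alpha_0$ form an open subgroup of $R(\alpha_0)$, so the proof is complete.
\end{proof}

Once the subgroup is open along a ball, the factors $u,u'$ in \eqref{e-key} do no more harm.

\begin{prop}\label{prop-rigid}
Some member of $\HH$ contains the rigid stabilizer of a ball.
\end{prop}

\begin{proof}
Take $H$ and $\alpha_0$ as in Proposition \ref{prop-limit}. The balls $\alpha_1,\dots,\alpha_r$ do not cover $X$, so some element of $\N$ maps their union into $\alpha_0$. Replacing $H$ by a conjugate, we may assume that $H\cap R(\alpha_i)$ is open in $R(\alpha_i)$ for all $i=1,\dots,r$. Let $P_i$ be the projection to $R(\alpha_i)$ of the stabilizer of $\alpha_i$ in $H$. It is an open subgroup of $R(\alpha_i)$, and it normalizes $H\cap R(\alpha_i)$. Let $K_i\leq R(\alpha_i)$ be the compact group of isometries of $\alpha_i$.

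We claim that the set of double cosets $P_i\backslash R(\alpha_i)/K_i$ is finite for some $i$. Suppose not, and let $E_i$ consist of $M+1$ elements in distinct double cosets. Apply Lemma \ref{lem-pigeon} with $n=0$, and put $i=i(t)$. The set $Y$ contains two distinct elements $\sigma,\tau$. The element \eqref{e-key} preserves $\alpha_i$, and acts on it as $\tau w\sigma^{-1}$ for some $w\in K_i$. Conjugation by $g\in R(X\setminus\alpha_i)$ does not change this restriction. So $\tau w\sigma^{-1}\in P_i$, and $\tau\in P_i\sigma K_i$. This contradiction proves the claim.

Fix such an $i$. Since $P_i$ is open and $K_i$ is compact, each double coset is a finite union of cosets of $P_i$. So $P_i$ has finite index, and $P_i=R(\alpha_i)$ by \ref{N1}. Therefore $H\cap R(\alpha_i)$ is normal in $R(\alpha_i)$. Being open it is non-trivial, hence equal to $R(\alpha_i)$.
\end{proof}

\subsection{Back from the limit}

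\begin{prop}\label{prop-open}
For every ball $\alpha$, the set of closed subgroups containing $R(\alpha)$ is open in $\sub(\N)$.
\end{prop}

\begin{proof}
Let $K$ be a compact open subgroup of $R(X\setminus\alpha)$. We truncate by the open subgroup $W=R(\alpha)\times K$ and saturate by $K$. If $p\colon W\to R(\alpha)$ is the projection, the map
\[\lambda\colon\sub(\N)\to\sub(R(\alpha)),\qquad H\mapsto p(H\cap W),\]
is continuous. By \ref{N2} the set of $H$ with $\lambda(H)=R(\alpha)$ is open. It contains every $H\geq R(\alpha)$, so it remains to show that conversely $\lambda(H)=R(\alpha)$ implies $H\geq R(\alpha)$.

Put $L=H\cap W$ and $K_0=L\cap K$, and let $K_1$ be the closure of the projection of $L$ to $K$. Then $K_0$ is a closed normal subgroup of $K_1$. The projection $L\to K_1/K_0$ is trivial on $K_0$, so it induces a homomorphism from $L/K_0\cong R(\alpha)$ to the profinite group $K_1/K_0$. This homomorphism is trivial, since $R(\alpha)$ is infinite and simple. So the projection of $L$ to $K$ lies in $K_0\leq L$. It follows that $L$ contains $p(L)=R(\alpha)$.
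\end{proof}

We obtain the commutator lemma for Neretin groups.

\begin{cor}\label{cor-comm}
Every confined subgroup of $\N$ contains the rigid stabilizer of a ball.
\end{cor}

\begin{proof}
By Proposition \ref{prop-rigid}, some limit of conjugates of $H$ contains a group $R(\alpha)$. By Proposition \ref{prop-open}, so does some conjugate $g^{-1}Hg$. Then $H\geq R(g\alpha)$, and $g\alpha$ contains a ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-conf}]
Suppose that $H\geq\st^0(F)$. Choose $|F|+1$ disjoint balls, and a non-trivial element supported in each. Any translate of $F$ misses one of these balls, so any conjugate of $H$ contains one of these elements. Hence $H$ is confined.

Conversely let $H$ be confined, and let $\HH$ be the closure of its conjugacy class. Every member of $\HH$ is confined. By Corollary \ref{cor-comm}, Proposition \ref{prop-open} and compactness, there are balls $\omega_1,\dots,\omega_s$ such that every member of $\HH$ contains one of the groups $R(\omega_j)$.

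Call a clopen set $\alpha$ \emph{good} if $R(\alpha)\leq H$. Clopen subsets of good sets are good. By Lemma \ref{lem-gen}, the union of two good sets that intersect is good. For every $g\in\N$, one of the sets $g\omega_j$ is good.

Call a set of one or two points \emph{bad} if it lies in no good set. There cannot be $s$ pairwise disjoint bad sets $S_1,\dots,S_s$. Indeed, by transitivity on tuples we could find $g$ with $S_j\subset g\omega_j$ for all $j$. Let $F_0$ be the union of a maximal family of pairwise disjoint bad sets. It is finite, and it meets every bad set. Fix $x_0\notin F_0$, and let $F\subset F_0$ be the set of points that lie in no good set.

A point $y\notin F$ lies in a good set, which contains some point $y'\notin F_0$ because it is infinite. The set $\{x_0,y'\}$ is not bad. Taking a union, we see that $y$ lies in a good set containing $x_0$. By compactness, every clopen set disjoint from $F$ is covered by finitely many good sets containing $x_0$, and is therefore good. This says that $\st^0(F)\leq H$. Finally $H$ permutes the good sets, so it preserves $F$.
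\end{proof}

The set $F$ is determined by $H$, as the set of points with a finite $H$-orbit.

\subsection{URS's and minimal actions}

We use the following observation twice. Given a finite set $F$ and $x\in X$, there are $g_n\in\N$ such that $g_ny\to x$ for all $y\in F$. Every element of $\st^0(\{x\})$ then belongs to $g_n\st^0(F)g_n^{-1}$ for $n$ large.

\begin{proof}[Proof of Corollary \ref{cor-urs}]
The cocycle identity gives $g\N_{x,m}g^{-1}=\N_{gx,m}$. So $\mathcal X_m$ is a conjugacy class, and it is also an orbit of the compact group $\operatorname{Aut}(T_{d,k})$. Hence it is a URS. The group $\N_{x,m}$ determines $x$, and then $m$ by Lemma \ref{lem-germs}, so these URS's are distinct.

Let $\HH$ be a URS other than $\{\{1\}\}$ and $\{\N\}$. Its members are proper confined subgroups. By Theorem \ref{thm-conf} and the observation, some $H\in\HH$ contains $\st^0(\{x\})$. The finite set associated with $H$ is then contained in $\{x\}$, and it is not empty since $H\neq\N$. By Lemma \ref{lem-germs} we have $H=\N_{x,m}$ for some $m\geq0$, and $\HH=\mathcal X_m$.
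\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-flow}]
Suppose that the action is not topologically free. The set $\N\setminus\{1\}$ is $\sigma$-compact. By Baire's theorem it contains a compact set $C$ such that the closed set of points of $Y$ fixed by some element of $C$ has non-empty interior. Finitely many translates of this set cover $Y$. Hence a single compact subset of $\N\setminus\{1\}$ meets all stabilizers, and all stabilizers are confined.

Let $\mathcal G$ be the set of pairs $(y,x)\in Y\times X$ such that $\st^0(\{x\})$ fixes $y$. It is invariant. It is closed, because an element of $\st^0(\{x\})$ belongs to $\st^0(\{x'\})$ for all $x'$ near $x$. It is non-empty by Theorem \ref{thm-conf}, the observation and the compactness of $Y$. By minimality it projects onto $Y$.

If $x\neq x'$, then $\st^0(\{x\})$ and $\st^0(\{x'\})$ generate $\N$ by Lemma \ref{lem-gen}. As $Y$ has no fixed point, $\mathcal G$ is the graph of a map $Y\to X$. This map is equivariant, and it is continuous since its graph is closed.
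\end{proof}

\section{Approximate lattices}\label{s-app}

The same approximation applies to subsets that are not subgroups, provided one can find a subgroup inside their image in $G_n/U_n$. For this we use the following form of the Breuillard--Green--Tao theorem.

\begin{thm}[{\cite[Th.\ 1.6]{BGT}}]\label{thm-bgt}
For every $K\geq1$ there is $K'$ with the following property. Let $S$ be a finite symmetric subset of a group, containing $1$, such that $S^2$ is covered by $K$ left translates of $S$. Then there are a subgroup $\Gamma$ and a normal subgroup $\Delta$ of $\Gamma$ such that $\Delta\subset S^4$, the quotient $\Gamma/\Delta$ is nilpotent, and $S$ is covered by $K'$ left cosets of $\Gamma$.
\end{thm}

The volume estimate below follows \cite{BCGM}. The use of a random conjugation in a finite symmetric group is in the spirit of \cite{Zhe}.

\begin{proof}[Proof of Theorem \ref{thm-app}]
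Suppose that $\Lambda$ is an approximate lattice, with $\Lambda^2\subset E\Lambda$ and $\N=\Lambda D$. Let $\mu$ be a left Haar measure. Fix a partition $\PP$, and use the notation of \S\ref{ss-trunc}. The set $\Lambda^{12}\subset E^{11}\Lambda$ meets every compact set in a finite set, so there is $m$ such that
\begin{equation}\label{e-discrete}
\Lambda^{12}\cap U_m=\{1\}.
\end{equation}
For $n>m$, put $q=|\PP_n|$ and $S_n=\Lambda^2\cap G_n$.

We first bound $|S_n|$ from below. If $\lambda x$ and $\lambda'x$ lie in $G_n$, with $\lambda,\lambda'\in\Lambda$, then $\lambda'\lambda^{-1}\in S_n$. Hence
\begin{equation}\label{e-vol}
\mu(G_n)\leq\sum_{\lambda\in\Lambda}\mu(G_n\cap\lambda D)=\int_D\#\{\lambda\in\Lambda:\lambda x\in G_n\}\,d\mu(x)\leq|S_n|\,\mu(D).
\end{equation}
By \eqref{e-discrete} the set $S_n$ maps injectively to $\sym(\PP_n)$. By \eqref{e-index} and \eqref{e-vol}, its image $\bar S_n$ has size at least $q!\,(d!)^{-q}\mu(U_0)/\mu(D)$.

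Next, $S_n^2$ lies in $E^3\Lambda\cap G_n$. If $x\in e\Lambda\cap G_n$, then $e\Lambda\cap G_n\subset xS_n$. So $\bar S_n^2$ is covered by $|E|^3$ left translates of $\bar S_n$. Theorem \ref{thm-bgt} gives subgroups $\Delta\leq\Gamma\leq\sym(\PP_n)$, where $\Gamma$ has index at most $B^q$ for some $B$ independent of $n$. By Lemma \ref{lem-alt} there is $\varepsilon>0$ such that, for $n$ large, $\Gamma$ contains $\alt(Z)$ with $|Z|\geq\varepsilon q\geq5$. This group is perfect and $\Gamma/\Delta$ is nilpotent, so
\begin{equation}\label{e-alt}
\alt(Z)\leq\Delta\subset\bar S_n^4.
\end{equation}

Now let $\gamma$ be a Haar random element of $G_n$. We consider two events. The first is $\gamma\in S_nU_m$. By \eqref{e-discrete} the cosets $bU_m$, $b\in S_n$, are disjoint. By \eqref{e-vol} this event therefore has probability at least $\mu(U_m)/\mu(D)$, a positive number independent of $n$.

For the second event, call two balls of $\PP_n$ \emph{siblings} if they lie in the same ball of $\PP_{n-1}$. Choose $\ell=\lfloor q/(2d)\rfloor$ disjoint four-element subsets of $\PP_n$, each made of two pairs of siblings. The event is that $\gamma^{-1}Z$ contains one of them. The set $\gamma^{-1}Z$ is uniformly distributed among subsets of size $|Z|$. It contains a given four-element set with probability $\rho=\binom{|Z|}{4}/\binom q4$, and $\rho\geq\varepsilon^4/2$ for $n$ large. It contains two given disjoint ones with probability at most $\rho^2$. By Chebyshev's inequality the second event fails with probability at most $1/(\ell\rho)$, which tends to $0$.

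So for $n$ large some $\gamma=bu$, with $b\in S_n$ and $u\in U_m$, satisfies both events. The group $\alt(\gamma^{-1}Z)$ then contains a product of two disjoint transpositions of siblings. Any element of $G_n$ inducing this permutation is a non-trivial element of $U_{n-1}\leq U_m$. By \eqref{e-alt} there is thus $a\in S_n^4$ such that $\gamma^{-1}a\gamma\in U_m\setminus\{1\}$. Then $b^{-1}ab$ is a non-trivial element of $\Lambda^{12}\cap U_m$, contradicting \eqref{e-discrete}.
\end{proof}

\end{document}
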